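# Sharp supremum bounds from the laws of increments: a majorizing measure theorem for arbitrary processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lower bound for the expected supremum of an arbitrary real stochastic process. It involves only the characteristic functions of the increments, and its constant is optimal. As a consequence, Talagrand's majorizing measure theorem holds for every process whose increments are Gaussian, with no assumption on their joint law. Such a process has the expected supremum of the corresponding Gaussian process up to a factor 12, and it is bounded or continuous exactly when that process is. The same bound gives the Bernoulli theorem without independence. For stochastic integrals with adapted integrands we prove an upper bound of the same form, and deduce a decoupling inequality in the supremum norm when the quadratic variation is translation invariant.

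## 1. Introduction

### 1.1. Sharp supremum bounds from the laws of increments

Let $(G_t)_{t\in T}$ be a centered Gaussian process and let $d(s,t)=\|G_s-G_t\|_{L^2(\Omega)}$. The majorizing measure theorem of Fernique [Fer75] and Talagrand [Tal87] states that, up to universal constants,

$$\mathbb E\sup_{t\in T}G_t\simeq \mathcal M_2(T,d),\qquad \mathcal M_\alpha(T,d):=\inf_{\mu}\sup_{t\in T}\int_0^\infty\Big(\log\frac1{\mu(B_t(r))}\Big)^{1/\alpha}\mathrm dr. \tag{1.1}$$

Here $\mu$ runs over the probability measures on $T$, and $B_t(r)$ is the open $d$-ball.

The upper bound in (1.1) needs only a tail estimate for each single increment, so arguments of this kind reach far beyond Gaussian processes. Cox and van Winden [CvW24] use them to bound suprema and Hölder norms of stochastic integrals indexed by a parameter. To see that such a bound is sharp one needs a lower bound, and for this [CvW24] turns to Gaussian examples: independent sequences and Brownian motion.

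This reflects a general restriction. The proofs of the lower bound in (1.1) known to us, including the recent ones in [Liu25, Zad26], use the joint law of the whole process. So do its extensions to stable, Bernoulli and infinitely divisible processes [Tal88, BL14, BM22, LZ26], to canonical processes with log-concave tails [HWW26], and to linear functionals of a random vector satisfying a relative entropy condition [PZ26].

Our first main result is a lower bound that, like chaining, looks at one increment at a time.

**Theorem 1.** *Let $T$ be a compact metric space and let $(X_t)_{t\in T}$ be a centered real process which is continuous in probability. Then there is a probability measure $\mu$ on $T$ such that*

$$\sup_{t\in T}\int_0^\infty\log\frac{1}{\int_T\big|\mathbb E\, e^{iy(X_s-X_t)}\big|\,\mathrm d\mu(s)}\,\frac{\mathrm dy}{y^2}\;\le\;\pi\,\mathbb E\sup_{t\in T}X_t. \tag{1.2}$$

*The constant $\pi$ cannot be lowered.*

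The proof combines two earlier ideas. Berman [Ber69, Ber84] deduced unboundedness from bivariate laws: if the Fourier transform of the occupation measure decays fast enough, that measure cannot have compact support. Lemma 3.1 is a quantitative form of this principle. Applied directly, it gives a bound with an average over $t$ inside the logarithm.

We apply it instead to the lifting of $X$ to a type class, a device due to Liu [Liu25] (see also [vH25]). This moves the average outside the logarithm, and a minimax argument then replaces it by a supremum. No comparison inequality, concentration inequality or partitioning scheme is used.

### 1.2. Processes with Gaussian increments

We say that $X$ has *Gaussian increments* if each random variable $X_s-X_t$ is Gaussian. Such a process need not be Gaussian (Remark 5.4), and then Slepian's lemma and Gaussian concentration are unavailable.

**Theorem 2.** *Let $T$ be countable and let $X$ be a centered process on $T$ with Gaussian increments. Let $G$ be a centered Gaussian process whose increments have the same variances $d(s,t)^2$. Then*

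$$\tfrac1{12}\,\mathbb E\sup_{t\in T}G_t\le\mathbb E\sup_{t\in T}X_t\le12\,\mathbb E\sup_{t\in T}G_t. \tag{1.3}$$

*The paths of $X$ are a.s. bounded if those of $G$ are, and a.s. unbounded otherwise. If $(T,d)$ is totally bounded, the same dichotomy holds for uniform continuity with respect to $d$.*

Thus (1.1) holds for all processes with Gaussian increments. Up to its constant, the second inequality in (1.3) is Talagrand's subgaussian comparison theorem. The first inequality, and the necessity of the Gaussian conditions for boundedness and continuity, are new. Section 5 also treats arbitrary drifts, lower deviations and Hölder seminorms.

More generally, Fourier decay with exponent $q$ forces a majorizing measure with the conjugate exponent.

**Theorem 3.** *In the setting of Theorem 1, let $d$ be a continuous pseudometric on $T$, and let $q,\alpha\in(1,\infty)$ satisfy $\frac1q+\frac1\alpha=1$. Suppose that*

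$$\big|\mathbb E\,e^{iy(X_s-X_t)}\big|\le\exp\big(-(y\,d(s,t))^q\big)\qquad\text{whenever } y\,d(s,t)\ge1.$$

*Then $\mathcal M_\alpha(T,d)\le44\,\mathbb E\sup_{t\in T}X_t$.*

Chaining gives the reverse inequality, up to a constant, when $\mathbb P(|X_s-X_t|>u\,d(s,t))\le2e^{-cu^\alpha}$ for all $u>0$ [LT91, Chapter 11]. Theorem 3 is therefore a converse to chaining. For stable processes it recovers [Tal88]. In Section 6 we derive in the same way a version of the Bernoulli theorem [BL14] in which the process need not be a sum of independent terms.

### 1.3. Stochastic integrals indexed by a parameter

Let $W$ be a cylindrical Wiener process on a separable Hilbert space $H$, and let $T$ be finite. For $t\in T$, let $\Phi(t)$ be a progressive $H$-valued process with $\mathbb E\|\Phi(t)\|_{L^2(\mathbb R_+;H)}<\infty$. Set

$$I(\Phi)(t)=\int_0^\infty\langle\Phi(t),\mathrm dW\rangle,\qquad d_\Phi(s,t)=\|\Phi(s)-\Phi(t)\|_{L^2(\mathbb R_+;H)}.$$

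Note that $d_\Phi$ is a random pseudometric. Let $\tilde I(\Phi)$ be the same integral against a cylindrical Wiener process independent of $\Phi$. Theorem 1 applies to $I(\Phi)$, and there is an upper bound of the same form.

**Theorem 4.** *For every deterministic probability measure $\mu$ on $T$,*

$$\mathbb E\max_{t\in T}I(\Phi)(t)\le4\,\mathbb E\max_{t\in T}\int_0^\infty\log\frac1{\int_Te^{-y^2d_\Phi(s,t)^2/2}\,\mathrm d\mu(s)}\,\frac{\mathrm dy}{y^2}. \tag{1.4}$$

*If $d_\Phi$ is a.s. invariant under a group acting transitively on $T$, then*

$$\mathbb E\max_{t\in T}I(\Phi)(t)\le12\,\mathbb E\max_{t\in T}\tilde I(\Phi)(t). \tag{1.5}$$

Estimate (1.4) requires no dimension condition on $T$ and no comparison of $d_\Phi$ with a fixed metric. The decoupling inequality (1.5) fails without invariance [Gar90, CG18]. It extends the upper bound of Marcus and Pisier [MP81] to Fourier series with adapted coefficients.

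For general adapted integrands, (1.2) and (1.4) do not match (Remark 7.3). We do not obtain a two-sided estimate in that generality.

## 2. Preliminaries and notation

We write $\mathcal P(T)$ for the Borel probability measures on $T$, with the weak topology, and $\Delta$ for the diameter of $(T,d)$. A process is *centered* if each $X_t$ is integrable with mean zero. In that case $\mathbb E\sup_TX$ means the supremum of $\mathbb E\max_FX$ over finite $F\subseteq T$. We set $\operatorname{osc}_TX=\sup_{s,t\in T}(X_s-X_t)$.

### 2.1. Two functionals

For a process $X$, a pseudometric $d$, a measure $\mu\in\mathcal P(T)$ and $y>0$, put $\varphi(s,t,y)=|\mathbb E\,e^{iy(X_s-X_t)}|$ and

$$\Lambda_\mu(t,y)=-\log\int_T\varphi(s,t,y)\,\mathrm d\mu(s),\qquad K_\mu(t)=\int_0^\infty\Lambda_\mu(t,y)\frac{\mathrm dy}{y^2},$$

$$L_\mu(t,y)=-\log\int_Te^{-y^2d(s,t)^2/2}\,\mathrm d\mu(s),\qquad J_\mu(t)=\int_0^\infty L_\mu(t,y)\frac{\mathrm dy}{y^2}.$$

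All four quantities take values in $[0,\infty]$, and $L_\mu(t,y)\le\Delta^2y^2/2$. If $\varphi(s,t,y)\le e^{-y^2d(s,t)^2/2}$ for all $s,t,y$, then $J_\mu\le K_\mu$. Equality holds when the increments are Gaussian with variances $d(s,t)^2$. We will use the identity

$$\int_0^\infty\min\Big(b,\frac{\sigma^2y^2}2\Big)\frac{\mathrm dy}{y^2}=\sigma\sqrt{2b},\qquad b,\sigma\ge0. \tag{2.1}$$

### 2.2. Classical tools

**(a) Poisson's inequality** [Gar07, Chapter II]. If $f$ is bounded and continuous on $\{\operatorname{Re}z\ge0\}$ and analytic in the interior, then for $\varepsilon>0$,

$$\log|f(\varepsilon)|\le\frac1\pi\int_{\mathbb R}\frac{\varepsilon}{\varepsilon^2+y^2}\log|f(iy)|\,\mathrm dy.$$

**(b) Type classes** [CT06, Section 11.1]. Let $T$ be finite and suppose that $n\mu(\{t\})$ is an integer for every $t$. Let $T_n\subseteq T^n$ be the set of words with empirical measure $\mu$. Then $\mu^{\otimes n}$ is constant on $T_n$, and $\mu^{\otimes n}(T_n)\ge(n+1)^{-\operatorname{card}T}$.

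**(c) The KKM lemma** [KKM29]. Let $F$ be finite and let $(C_t)_{t\in F}$ be closed subsets of $\mathcal P(F)$. If every $\mu\in\mathcal P(F)$ lies in $C_t$ for some $t\in\operatorname{supp}\mu$, then $\bigcap_{t\in F}C_t\neq\emptyset$.

**(d) The entropy inequality.** For probability measures $\rho,\nu$ on a finite set, $\int f\,\mathrm d\rho\le D(\rho|\nu)+\log\int e^f\mathrm d\nu$, where $D$ denotes relative entropy.

## 3. A lower bound for the supremum of an arbitrary process

### 3.1. The bound for a prescribed measure

**Lemma 3.1.** *Let $\nu$ be a finitely supported probability measure on $\mathbb R$, and let $\hat\nu(y)=\int e^{iyx}\mathrm d\nu(x)$. Then*

$$\frac1\pi\int_0^\infty\log\frac1{|\hat\nu(y)|^2}\,\frac{\mathrm dy}{y^2}\le\max\operatorname{supp}\nu-\int x\,\mathrm d\nu(x).$$

*Proof.* Let $a=\max\operatorname{supp}\nu$ and $f(z)=\int e^{z(x-a)}\mathrm d\nu(x)$. This entire function is bounded by $1$ on the right half-plane, and $|f(iy)|=|\hat\nu(y)|$. By (a) and Jensen's inequality,

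$$\frac1\pi\int_{\mathbb R}\frac{-\log|\hat\nu(y)|}{\varepsilon^2+y^2}\,\mathrm dy\le-\frac{\log f(\varepsilon)}{\varepsilon}\le a-\int x\,\mathrm d\nu(x).$$

The integrand is nonnegative and even. The claim follows by monotone convergence as $\varepsilon\downarrow0$. ∎

The next theorem is the main result of this section. The event $A$ will be needed for the almost sure statements in Theorem 2.

**Theorem 3.2.** *Let $X$ be any real process on a finite set $T$, let $\mu\in\mathcal P(T)$, and let $A$ be an event of probability $e^{-b}>0$. Then*

$$\mathbb E\Big[\max_TX-\int X\,\mathrm d\mu\;\Big|\;A\Big]\ge\frac1\pi\int_0^\infty\Big(\int\Lambda_\mu(t,y)\,\mathrm d\mu(t)-b\Big)_+\frac{\mathrm dy}{y^2}. \tag{3.1}$$

*In particular, if $X$ is centered and $m\colon T\to\mathbb R$, then*

$$\mathbb E\max_T(X+m)\ge\int m\,\mathrm d\mu+\frac1\pi\int K_\mu\,\mathrm d\mu. \tag{3.2}$$

*Proof.* Write $\Lambda(y)=\int\Lambda_\mu(t,y)\,\mathrm d\mu(t)$. Suppose first that $\mu$ has rational weights, and take $n$ and $T_n$ as in (b). Let $(X^j,1_{A^j})$, $1\le j\le n$, be independent copies of $(X,1_A)$. Define

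$$S_{\mathbf t}=\sum_{j=1}^nX^j_{t_j}\quad(\mathbf t\in T_n),\qquad\nu=\frac1{\operatorname{card}T_n}\sum_{\mathbf t\in T_n}\delta_{S_{\mathbf t}}.$$

Each letter of a uniformly chosen word in $T_n$ has law $\mu$. Hence the mean of $\nu$ is $\sum_j\int X^j\mathrm d\mu$, and its support is bounded above by $\sum_j\max_TX^j$. Lemma 3.1 gives, pointwise on $\Omega$,

$$\frac1\pi\int_0^\infty\log\frac1{|\hat\nu(y)|^2}\frac{\mathrm dy}{y^2}\le\sum_{j=1}^n\Big(\max_TX^j-\int X^j\mathrm d\mu\Big). \tag{3.3}$$

By independence of the copies,

$$\mathbb E|\hat\nu(y)|^2\le\frac1{(\operatorname{card}T_n)^2}\sum_{\mathbf t\in T_n}\sum_{\mathbf s\in T_n}\prod_{j=1}^n\varphi(s_j,t_j,y).$$

By (b), the uniform measure on $T_n$ is at most $(n+1)^{\operatorname{card}T}\mu^{\otimes n}$. We use this for the sum over $\mathbf s$. For every $\mathbf t\in T_n$,

$$\int_{T^n}\prod_{j=1}^n\varphi(s_j,t_j,y)\,\mathrm d\mu^{\otimes n}(\mathbf s)=\exp\Big(-\sum_{j=1}^n\Lambda_\mu(t_j,y)\Big)=e^{-n\Lambda(y)},$$

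because $\mathbf t$ has empirical measure $\mu$. Therefore

$$\mathbb E|\hat\nu(y)|^2\le(n+1)^{\operatorname{card}T}e^{-n\Lambda(y)}.$$

The event $A_n=\bigcap_jA^j$ has probability $e^{-nb}$, so conditioning on it increases this bound by at most a factor $e^{nb}$. Jensen's inequality and $|\hat\nu|\le1$ now yield

$$\mathbb E\Big[\log\frac1{|\hat\nu(y)|^2}\;\Big|\;A_n\Big]\ge\big(n\Lambda(y)-nb-\operatorname{card}(T)\log(n+1)\big)_+.$$

Take the expectation of (3.3) given $A_n$ and divide by $n$. The right-hand side becomes the left-hand side of (3.1). Letting $n\to\infty$ and applying Fatou's lemma proves (3.1).

For general $\mu$ we may assume that the left-hand side of (3.1) is finite. Then $\max_TX-X_t$ is integrable on $A$ for each $t\in\operatorname{supp}\mu$. Approximate $\mu$ by rational measures with the same support. The left-hand sides converge, and Fatou's lemma applies on the right.

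Finally, adding $m$ to $X$ does not change $\varphi$. Thus (3.2) is the case $A=\Omega$ of (3.1). ∎

### 3.2. Existence of a majorizing measure

*Proof of Theorem 1.* We may assume that $E:=\mathbb E\sup_TX$ is finite. Since $X$ is continuous in probability, $s\mapsto\varphi(s,t,y)$ is continuous. Hence $\mu\mapsto\Lambda_\mu(t,y)$ is continuous with values in $[0,\infty]$, and $\mu\mapsto K_\mu(t)$ is lower semicontinuous by Fatou's lemma. The sets

$$C_t=\{\mu\in\mathcal P(T):K_\mu(t)\le\pi E\}$$

are therefore closed.

Let $F\subseteq T$ be finite and $\mu\in\mathcal P(F)$. By (3.2) we have $\int K_\mu\,\mathrm d\mu\le\pi E$, so $\mu\in C_t$ for some $t\in\operatorname{supp}\mu$. By (c), $\bigcap_{t\in F}C_t$ is nonempty. Compactness of $\mathcal P(T)$ gives a measure in $\bigcap_{t\in T}C_t$, which proves (1.2).

For optimality, let $T=\{1,\dots,n\}$ and $X_t=1-\xi_t$, with $\xi_t$ independent standard exponential variables. Then $\mathbb E\max_TX\le1$, and $\varphi(s,t,y)=(1+y^2)^{-1}$ for $s\ne t$. Every $\mu$ gives mass at most $1/n$ to some point, so

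$$\max_{t\in T}K_\mu(t)\ge\int_0^\infty-\log\Big(\frac1n+\frac{1-1/n}{1+y^2}\Big)\frac{\mathrm dy}{y^2}.$$

As $n\to\infty$, the right-hand side increases to $\int_0^\infty\log(1+y^2)\,y^{-2}\,\mathrm dy=\pi$. ∎

**Remark 3.3.** In this example $-X$ has the same increment laws as $X$, but $\mathbb E\max_T(-X)\sim\log n$. So no functional of the increment laws can give a two-sided estimate for all processes. For the same reason, Theorem 1 does not contain the results of [PZ26, HWW26], which cover variables with exponential tails.

### 3.3. From Fourier decay to balls

*Proof of Theorem 3.* Assume that $E:=\mathbb E\sup_TX$ is finite. For $\mu=\frac12(\delta_s+\delta_t)$, inequality (3.2) gives

$$\pi E\ge d(s,t)\log\frac2{1+e^{-1}},$$

by restricting the integral to $y\ge1/d(s,t)$. Hence $\Delta\le9E$.

Now take $\mu$ from Theorem 1 and fix $t\in T$. Set $\ell(r)=-\log\mu(B_t(r))$. For $n\ge1$ put

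$$r_n=\sup\{r>0:\ell(r)\ge2^n\},\qquad y_n=2^{n/q}/r_n,$$

with $\sup\emptyset=0$. The sequence $(y_n)$ is nondecreasing.

If $y>y_n$, choose $r<r_n$ with $(yr)^q\ge2^n$. Splitting $T$ into $B_t(r)$ and its complement shows that $\int\varphi(s,t,y)\,\mathrm d\mu(s)\le2e^{-2^n}$. Thus $\Lambda_\mu(t,y)\ge2^{n-1}$ for $y>y_n$. It follows that

$$\Lambda_\mu(t,y)\ge\sum_{n\ge1}2^{n-2}1_{\{y>y_n\}},\qquad\text{and so}\qquad\frac14\sum_{n\ge1}2^{n/\alpha}r_n\le K_\mu(t)\le\pi E.$$

In particular $r_n\to0$. We have $\ell=0$ on $(\Delta,\infty)$, $\ell<2$ on $(r_1,\Delta]$, and $\ell<2^{n+1}$ on $(r_{n+1},r_n]$. Therefore

$$\int_0^\infty\ell(r)^{1/\alpha}\mathrm dr\le2\Delta+2\sum_{n\ge1}2^{n/\alpha}r_n\le(18+8\pi)E\le44E.\qquad∎$$

## 4. An upper bound of the same form

The following proposition is a chaining argument with Gibbs measures in place of nets. The method is that of [AB07], and for deterministic $d$ the functional $J_\mu$ appears in [Liu25]. We need explicit constants and a random metric. Set

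$$\kappa=\frac{5\sqrt{17}}{4\log4}<3.72,\qquad\text{so that}\qquad\pi\kappa<12.$$

**Proposition 4.1.** *Let $Y$ be a centered process on a finite set $T$, and let $d$ be a random pseudometric on $T$. Suppose that*

$$\mathbb E\exp\Big(\lambda(Y_s-Y_t)-\frac{\lambda^2}2d(s,t)^2\Big)\le1,\qquad s,t\in T,\ \lambda>0. \tag{4.1}$$

*Then $\mathbb EY_U\le\kappa\,\mathbb EJ_\mu(U)$ for every deterministic $\mu\in\mathcal P(T)$ and every random point $U\in T$.*

*Proof.* Assume that $\mathbb EJ_\mu(U)<\infty$. Write $L(y)=L_\mu(U,y)$ and define

$$\mathrm d\rho_y(s)=e^{L(y)-y^2d(s,U)^2/2}\,\mathrm d\mu(s),\qquad a(y)=\int Y\,\mathrm d\rho_y.$$

Each $\rho_y$ is a random probability measure, and $a(y)\to\int Y\mathrm d\mu$ as $y\to0$.

Since $J_\mu(U)<\infty$, the set $\{s:d(s,U)=0\}$ a.s. has positive $\mu$-measure, and $\rho_y$ concentrates on it as $y\to\infty$. Letting $\lambda\to\infty$ in (4.1) shows that $Y_s=Y_t$ a.s. on $\{d(s,t)=0\}$. Hence $a(y)\to Y_U$ as $y\to\infty$. Both limits hold in $L^1(\Omega)$, because $|a(y)|\le\max_T|Y|$.

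Fix $y>0$ and let $\lambda=4y/\sqrt{17}$. The triangle inequality and $(u+v)^2\le17u^2+\frac{17}{16}v^2$ give

$$\lambda^2d(s,s')^2\le16y^2d(s,U)^2+y^2d(s',U)^2.$$

Together with Jensen's inequality, this implies

$$Z:=\iint e^{\lambda(Y_s-Y_{s'})-\lambda^2d(s,s')^2/2}\,\mathrm d\mu(s)\,\mathrm d\mu(s')\ge\exp\big(\lambda(a(4y)-a(y))-L(4y)-L(y)\big).$$

We have $\mathbb EZ\le1$ by (4.1), and $\log Z\le Z-1$. Thus

$$\mathbb E\big[a(4y)-a(y)\big]\le\frac{\sqrt{17}}{4y}\,\mathbb E\big[L(4y)+L(y)\big].$$

Sum this over $y=4^{k+\theta}$, $k\in\mathbb Z$. The left-hand side telescopes to $\mathbb EY_U$. Averaging over $\theta\in[0,1]$ gives

$$\mathbb EY_U\le\frac{\sqrt{17}}{4\log4}\,\mathbb E\int_0^\infty\big(L(4y)+L(y)\big)\frac{\mathrm dy}{y^2}=\kappa\,\mathbb EJ_\mu(U).\qquad∎$$

## 5. Application: processes with Gaussian increments

Throughout this section $d$ is deterministic. We begin with a comparison theorem in which neither process has to be Gaussian. When $X$ is Gaussian, it is [vH25, Theorem 1.3] with an explicit constant, and we handle the drift as is done there.

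**Theorem 5.1.** *Let $X$ and $Y$ be centered processes on a finite pseudometric space $(T,d)$. Suppose that for all $s,t\in T$ and $y>0$,*

$$\big|\mathbb E\,e^{iy(X_s-X_t)}\big|\le e^{-y^2d(s,t)^2/2},\qquad\mathbb E\,e^{y(Y_s-Y_t)}\le e^{y^2d(s,t)^2/2}.$$

*Then $\mathbb E\max_T(\frac1{12}Y+m)\le\mathbb E\max_T(X+m)$ for every $m\colon T\to\mathbb R$.*

*Proof.* Let $U$ be a maximizer of $\frac1{12}Y+m$, and let $\mu$ be the law of $U$. By Proposition 4.1, the inequality $J_\mu\le K_\mu$, and (3.2),

$$\mathbb E\max_T\big(\tfrac1{12}Y+m\big)\le\frac\kappa{12}\int J_\mu\,\mathrm d\mu+\int m\,\mathrm d\mu\le\frac1\pi\int K_\mu\,\mathrm d\mu+\int m\,\mathrm d\mu\le\mathbb E\max_T(X+m).\qquad∎$$

Next we prove a substitute for the lower deviation half of Gaussian concentration.

**Proposition 5.2.** *In the setting of Theorem 2, suppose that $\Delta<\infty$, and let $g=\mathbb E\sup_TG\in[0,\infty]$. Then*

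$$\mathbb P\Big(\operatorname{osc}_TX<\frac g{12}-\frac{u\Delta}\pi\Big)\le e^{-u^2/2},\qquad u>0.$$

*Proof.* Let $a\in\mathbb R$, and suppose that $A=\{\operatorname{osc}_TX\le a\}$ has probability $e^{-b}$ with $b<u^2/2$. It suffices to show that $a\ge g/12-u\Delta/\pi$.

Let $F\subseteq T$ be finite and let $\mu$ be the law of a maximizer of $G$ on $F$. Proposition 4.1 gives $\kappa\int J_\mu\,\mathrm d\mu\ge\mathbb E\max_FG$. We have $\Lambda_\mu=L_\mu\le\Delta^2y^2/2$, so (3.1) and (2.1) yield

$$a\ge\frac1\pi\Big(\int J_\mu\,\mathrm d\mu-\Delta\sqrt{2b}\Big)\ge\frac1{12}\,\mathbb E\max_FG-\frac{u\Delta}\pi.$$

Now take the supremum over $F$. ∎

*Proof of Theorem 2.* Both $X$ and $G$ satisfy both hypotheses of Theorem 5.1. Applying that theorem in the two possible orders, on finite subsets of $T$, gives (1.3).

*Boundedness.* If $g=\mathbb E\sup_TG<\infty$, then (1.3) for $X$ and $-X$ shows that $X$ is a.s. bounded. If $g=\infty$ and $\Delta<\infty$, then $X$ is a.s. unbounded by Proposition 5.2. If $\Delta=\infty$, then for every $a$,

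$$\mathbb P(\operatorname{osc}_TX\le a)\le\inf_{s,t}\mathbb P(|X_s-X_t|\le a)=0.$$

These criteria depend only on $d$, so they apply equally to $G$.

*Continuity.* Let $(T,d)$ be totally bounded, with covering numbers $N(\delta)$. Put

$$g(\delta)=\sup_{t\in T}\mathbb E\sup_{B_t(\delta)}G,\qquad g_0=\lim_{\delta\downarrow0}g(\delta),\qquad\omega(\delta)=\sup_{d(s,t)\le\delta}|X_s-X_t|.$$

We show that $X$ is a.s. uniformly continuous if $g_0=0$, and a.s. not uniformly continuous if $g_0>0$. This criterion again depends only on $d$.

Suppose that $0<\eta<g_0$. Fix $u>0$ and let $\delta\le\pi\eta/(48u)$. There is a ball $B$ of radius $\delta$ with $\mathbb E\sup_BG\ge\eta$. Proposition 5.2, applied on $B$, gives

$$\mathbb P\big(\omega(2\delta)<\eta/24\big)\le e^{-u^2/2}.$$

These events increase as $\delta\downarrow0$, and their union contains the event of uniform continuity. Since $u$ is arbitrary, that event is null.

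Suppose that $g_0=0$. Sudakov's inequality for $G$ [LT91, Theorem 3.18] gives $N(\varepsilon)\le N(\delta)\exp(Cg(\delta)^2/\varepsilon^2)$. Hence $\varepsilon\sqrt{\log N(\varepsilon)}\to0$ as $\varepsilon\downarrow0$.

Let $p$ map $T$ onto a net of $N(\delta)$ points, fixing the net, with $d(t,p(t))<\delta$. Set

$$Y_t=X_t-X_{p(t)},\qquad G'_t=G_t-G_{p(t)}+\sqrt2\,\delta\,\gamma_{p(t)},$$

where the $\gamma$'s are standard Gaussian variables, independent of each other and of $G$. If $p(s)=p(t)$, then $Y_s-Y_t$ and $G'_s-G'_t$ have the same law. Otherwise $\mathbb Ee^{y(Y_s-Y_t)}\le e^{2y^2\delta^2}$ by the Cauchy–Schwarz inequality, while $G'_s-G'_t$ has variance at least $4\delta^2$. Thus Theorem 5.1 compares $\pm Y$ with $G'$.

Gaussian concentration for $G'$ on each cell, and a union bound over the cells, give

$$\mathbb E\sup_T|Y|\le24\,\mathbb E\sup_TG'\le24\big(g(\delta)+\delta\sqrt{6\log N(\delta)}\big).$$

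If $d(s,t)\le\delta$, then $d(p(s),p(t))\le3\delta$. Therefore

$$\mathbb E\,\omega(\delta)\le2\,\mathbb E\sup_T|Y|+3\delta\sqrt{2\log(2N(\delta)^2)}\longrightarrow0\qquad(\delta\downarrow0).\qquad∎$$

The theorem also applies to the generalized Hölder seminorms of [CvW24]. For a countable metric space $(M,d_M)$ and a positive function $w$, put

$$|X|_{C_w}=\sup_{s\ne t}\frac{|X_s-X_t|}{w(d_M(s,t))}.$$

**Corollary 5.3.** *Suppose that $X$ has the same four-dimensional distributions as a centered Gaussian process $G$ on $M$. Then*

$$\tfrac1{12}\,\mathbb E|G|_{C_w}\le\mathbb E|X|_{C_w}\le12\,\mathbb E|G|_{C_w}.$$

*Moreover, $|X|_{C_w}$ is a.s. finite if $|G|_{C_w}$ is, and a.s. infinite otherwise.*

*Proof.* The process $(X_s-X_t)/w(d_M(s,t))$, indexed by the pairs $s\ne t$, has Gaussian increments. Apply Theorem 2. ∎

In particular, Lévy's modulus $\sqrt{h\log(1/h)}$ is the optimal one for every process with the four-dimensional distributions of Brownian motion.

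**Remark 5.4.** Let $G$ have a positive density $f$ on $\mathbb R^n$, with $n\ge3$. Let $h\neq0$ be continuous and compactly supported, with $\int h=0$. For small $\varepsilon>0$, the function $f(x)+\varepsilon\prod_jh(x_j)$ is a non-Gaussian density with the same two-dimensional marginals as $f$. So Theorem 2 covers an infinite-dimensional family of laws for each nondegenerate covariance.

**Remark 5.5.** The Fourier hypothesis cannot be replaced by two-sided tail estimates. Let $R$ be the norm of a standard Gaussian vector in $\mathbb R^3$. Let $U_1,U_2,\dots$ be independent, uniform on $[-1,1]$, and independent of $R$. The variables $X_k=RU_k$ are uncorrelated standard Gaussians, and

$$\tfrac18e^{-u^2/2}\le\mathbb P(X_k-X_l>u)\le\mathbb P(R>u/2),\qquad k\ne l,\ u>0.$$

Nevertheless $\sup_kX_k\le R$.

## 6. Intermezzo: the Bernoulli theorem

Let $T\subset\mathbb R^n$ be finite, and let $\gamma$ be a standard Gaussian vector in $\mathbb R^n$. Define

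$$\psi_y(s,t)=\sum_{m=1}^n\min\big(y^2(s_m-t_m)^2,1\big),\qquad\mathcal B(T)=\inf\Big\{\max_{t\in T}\|u(t)\|_1+\mathbb E\max_{t\in T}\langle\gamma,v(t)\rangle\Big\},$$

where the infimum is over all decompositions $t=u(t)+v(t)$.

**Theorem 6.1.** *If $X$ is a centered process on $T$ with $\varphi(s,t,y)\le e^{-\psi_y(s,t)/6}$ for all $s,t,y$, then $\mathcal B(T)\le200\pi\,\mathbb E\max_TX$.*

The hypothesis holds for $X_t=\sum_mU_mt_m$ with $U_m$ independent and uniform on $[-1,1]$, since $|\sin a|/|a|\le e^{-\min(a^2,1)/6}$. By Jensen's inequality, replacing the $U_m$ by random signs can only increase the expected maximum. So Theorem 6.1 contains the theorem of Bednorz and Latała [BL14].

Other proofs of that theorem appear in [LZ26, BMM26], and [LZ26] reports a further one which we have not seen. The decomposition below follows the ideas of [Tal21, Chapter 9] and [LZ26]. The new ingredient is that Theorem 1 supplies the measure.

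*Proof.* Let $E=\mathbb E\max_TX$ and take $\mu$ from Theorem 1. For $k\in\mathbb Z$ put

$$y_k=2^k,\qquad\lambda_k(t)=-\log\int e^{-\psi_{y_k}(s,t)/6}\,\mathrm d\mu(s).$$

Since $\psi_y$ is nondecreasing in $y$, (1.2) implies

$$\sum_{k\in\mathbb Z}\lambda_k(t)/y_k\le2\pi E,\qquad t\in T. \tag{6.1}$$

The probability measure $\mathrm d\rho_k^t(s)=e^{\lambda_k(t)-\psi_{y_k}(s,t)/6}\mathrm d\mu(s)$ satisfies $D(\rho_k^t|\mu)+\frac16\int\psi_{y_k}(\cdot,t)\,\mathrm d\rho_k^t=\lambda_k(t)$. Hence

$$D(\rho_k^t|\mu)\le\lambda_k(t),\qquad\int\psi_{y_k}(\cdot,t)\,\mathrm d\rho^t_k\le6\lambda_k(t). \tag{6.2}$$

Let $\Delta$ be the Euclidean diameter of $T$, and fix $N\geq1$ with $2^N\ge\Delta$. Under $\mathbb E^t$, let $S_{-N},\dots,S_N$ be independent, with $S_{-N}\sim\mu$ and $S_k\sim\rho^t_k$ for $k>-N$. For each coordinate $m$, let $\tau_m$ be the first $k<N$ with

$$|S_{k+1,m}-S_{k,m}|>2/y_k,$$

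and set $\tau_m=N$ if there is none. Define $v(t)_m=\mathbb E^tS_{\tau_m,m}$ and $u(t)=t-v(t)$.

*The $\ell^1$ part.* Fix $m$, and let $j$ be the first index with $|S_{j,m}-t_m|>1/y_j$. If there is none, then $\tau_m=N$ and $|S_{\tau_m,m}-t_m|\le2^{-N}$. Otherwise $j>-N$ and $\tau_m\ge j-1$, so

$$|S_{\tau_m,m}-t_m|\le\frac1{y_{j-1}}+\sum_{k\ge j-1}\frac2{y_k}=\frac{10}{y_j}.$$

Summing over $m$ and using (6.2) and (6.1), we find

$$\|u(t)\|_1\le n2^{-N}+10\sum_{j=-N+1}^N\frac{\mathbb E^t\psi_{y_j}(S_j,t)}{y_j}\le n2^{-N}+120\pi E.$$

*The Gaussian part.* For $-N\le k<N$, set $V_{k,m}=(S_{k+1,m}-S_{k,m})1_{\{\tau_m>k\}}$. The vector $V_k$ is a function of $(S_{-N},\dots,S_{k+1})$, and this function does not depend on $t$. Moreover,

$$v(t)=\int s\,\mathrm d\mu(s)+\sum_k\mathbb E^tV_k.$$

Since $y_k|V_{k,m}|\le2$, we have

$$y_k^2\|V_k\|_2^2\le4\psi_{y_k}(S_k,t)+4\psi_{y_{k+1}}(S_{k+1},t).$$

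By (6.2), the $\mathbb E^t$-expectation of the right-hand side is at most $24(\lambda_k(t)+\lambda_{k+1}(t))$. For $k=-N$ there is an extra term $4y_{-N}^2\Delta^2$.

Let $Z_k(\gamma)$ be the integral of $\exp(y_k\langle\gamma,V_k\rangle-\frac12y_k^2\|V_k\|_2^2)$ when all the $S_l$ are independent with law $\mu$. Then $Z_k$ does not depend on $t$, and $\mathbb EZ_k(\gamma)=1$. By (d) and (6.2),

$$y_k\langle\gamma,\mathbb E^tV_k\rangle\le\log Z_k(\gamma)+\tfrac12y_k^2\,\mathbb E^t\|V_k\|_2^2+\sum_{l\le k+1}\lambda_l(t).$$

Divide by $y_k$ and sum over $k$. The last two terms contribute at most

$$2^{1-N}\Delta^2+(36+4)\sum_l\lambda_l(t)/y_l.$$

Now use (6.1), take the maximum over $t$, and note that $\mathbb E\log Z_k(\gamma)\le0$. This gives

$$\mathbb E\max_{t\in T}\langle\gamma,v(t)\rangle\le2^{1-N}\Delta^2+80\pi E.$$

Adding the two estimates and letting $N\to\infty$ completes the proof. ∎

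## 7. Application: stochastic integrals indexed by a parameter

*Proof of Theorem 4.* By the Burkholder–Davis–Gundy inequality, $I(\Phi)$ is centered. The stochastic exponential of $\lambda\int_0^\cdot\langle\Phi(s)-\Phi(t),\mathrm dW\rangle$ is a nonnegative supermartingale, so (4.1) holds with $d=d_\Phi$. Apply Proposition 4.1 with $U$ a maximizer of $I(\Phi)$. This gives (1.4), with $\kappa$ in place of $4$.

Suppose now that $d_\Phi$ is invariant under a transitive group, and let $\mu$ be the uniform measure. Then $J_\mu(t)$ does not depend on $t$. Given $\Phi$, the process $\tilde I(\Phi)$ is centered Gaussian with metric $d_\Phi$. Applying (3.2) conditionally yields

$$\max_{t\in T}J_\mu(t)=\int J_\mu\,\mathrm d\mu\le\pi\,\mathbb E\Big[\max_T\tilde I(\Phi)\;\Big|\;\Phi\Big].$$

Since $\pi\kappa<12$, (1.5) follows. ∎

**Example 7.1** (Adapted Fourier series). Let $\beta_k$ be finitely many independent complex Brownian motions, with standard real and imaginary parts. Let $a_k$ be progressive complex processes such that $\sigma_k=\|a_k\|_{L^2(\mathbb R_+)}$ is integrable. The real part of $\sum_ke^{ikx}\int a_k\,\mathrm d\beta_k$ has

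$$d_\Phi(x,x')^2=\sum_k\sigma_k^2|e^{ikx}-e^{ikx'}|^2,$$

which is translation invariant. Apply (1.5) on the $2^j$-th roots of unity and let $j\to\infty$. This gives

$$\mathbb E\sup_x\operatorname{Re}\sum_ke^{ikx}\int_0^\infty a_k\,\mathrm d\beta_k\le12\,\mathbb E\sup_x\operatorname{Re}\sum_k\sigma_k\zeta_ke^{ikx},$$

where the $\zeta_k$ are independent copies of $\beta_k(1)$, independent of $(\sigma_k)$. The right-hand side is described by the theorem of Marcus and Pisier [MP81].

**Remark 7.2.** The weights of [CvW24] correspond to one choice of $\mu$. Let $T=\{0,\dots,n\}$, $\Phi(0)=0$ and $\sigma_k=\|\Phi(k)\|_{L^2(\mathbb R_+;H)}$. Take $\mu(\{k\})=\frac1{2k(k+1)}$ for $k\ge1$, and put the remaining mass at $0$. For $k\geq1$,

$$L_\mu(k,y)\le\min\big(\log2,\tfrac12\Delta^2y^2\big)+\min\big(\log(k(k+1)),\tfrac12\sigma_k^2y^2\big),$$

and for $k=0$ the first term suffices. Since $\Delta\le2\max_k\sigma_k$, (2.1) and (1.4) give

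$$\mathbb E\max_kI(\Phi)(k)\le C\,\mathbb E\max_{k\geq1}\sqrt{1+\log k}\;\sigma_k.$$

This is [CvW24, Theorem 1] for first moments of scalar integrals at the terminal time. We do not treat the higher moments, vector values or semigroups covered there.

**Remark 7.3.** Inequality (1.4) cannot be reversed for general adapted integrands. Let $I(\Phi)(t)$, $1\le t\le n$, be independent Brownian motions stopped at their exit times $\tau_t$ from $[-1,1]$. Their maximum is at most $1$.

Given $\mu$, choose $t$ with $\mu(\{t\})\le1/n$. On the event $\{\tau_t\ge1\}$, whose probability is positive and independent of $n$, we have $d_\Phi(s,t)\ge1$ for all $s\ne t$. On this event

$$L_\mu(t,y)\ge\big(\min(\log n,y^2/2)-\log2\big)_+.$$

So the right-hand side of (1.4) tends to infinity with $n$, uniformly in $\mu$. This is why the lower bound is formulated with characteristic functions and not with the quadratic variation.
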